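# Noncollapsed steady Ricci solitons on resolutions of cyclic quotient singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct 4-dimensional, κ-noncollapsed steady gradient Ricci solitons with positive scalar curvature and arbitrarily large second Betti number. They exist on the minimal resolution of every cyclic quotient singularity $\mathbb C^2/\Gamma$ whose exceptional divisor contains no $(-2)$-curve, and they are asymptotic to the cylinder $\mathbb R\times S^3/\Gamma$. We obtain them as limits of asymptotically conical expanding solitons. These in turn come from the degree theory of Bamler and Chen, which we localize to solitons with half non-negative isotropic curvature. Within this class, the only soliton over the flat cone is Kähler, and this allows us to compute the degree.

## 1. Introduction

### 1.1. Motivation and brief summary of the main results

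Steady gradient solitons are the basic models for slowly forming singularities of the Ricci flow. By Perelman's work [Per], only κ-noncollapsed ones can arise on closed manifolds. In dimension 3, the Bryant soliton is the only non-flat example [Br].

In dimension 4 the classification is open. To our knowledge, the known noncollapsed examples that are not Ricci flat are the following, up to quotients:

- the Bryant soliton, and the product of the 3-dimensional Bryant soliton with a line;
- Lai's solitons on $\mathbb R^4$ [Lai];
- Appleton's solitons on the line bundles $\mathcal O(-b)\to\mathbb{CP}^1$, $b\ge3$ [App].

All of them have $b_2\le1$ and an isometry group of dimension at least 3. The structure theory in [CDM, BCDMZ] singles out the solitons asymptotic to a cylinder $\mathbb R\times S^3/\Gamma$ (see also [HS]), but does not tell us which of these exist.

**Question 1.1.** *Which space forms $S^3/\Gamma$ occur at infinity of a smooth, noncollapsed steady soliton? Can such a soliton have $b_2>1$?*

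We answer the second question affirmatively and realize every value $b_2\geq 1$ on infinitely many manifolds. Toward the first, we show that a lens space occurs whenever its Hirzebruch–Jung continued fraction has no entry equal to 2.

### 1.2. Historical context

Appleton's construction is the closest predecessor of ours. It uses a $U(2)$-symmetry to reduce the soliton equation to an ODE, which is impossible when $b_2>1$. Steady *Kähler* solitons with large $b_2$ exist on crepant resolutions [BM], but they are collapsed. The idea of obtaining steady solitons from expanding solitons with degenerating cones is due to Lai [Lai]. She used Deruelle's expanders [Der], which have positive curvature operator and therefore live on $\mathbb R^n$.

Bamler and Chen [BC] removed the need for positive curvature in dimension 4 by means of a degree theory. They do not consider steady solitons, and their properness theorem requires the second homology to vanish. Expanding *Kähler* solitons on resolutions were constructed and classified in [FIK, CD, CDS]. Kähler cones may also have non-Kähler expanders [BCC].

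The curvature condition that we use is preserved by the Ricci flow [Ham]; see [RS] for its relation to Kähler geometry.

### 1.3. Statement of the results

Fix coprime integers $n>q\ge1$. Let $\Gamma\subset U(2)$ be generated by $\operatorname{diag}(e^{2\pi i/n},e^{2\pi iq/n})$, and let $g_N$ be the metric of curvature 1 on $N=S^3/\Gamma$. Let $\pi:X\to\mathbb C^2/\Gamma$ be the minimal resolution, with its complex orientation. Its exceptional divisor is a chain of $k$ spheres with self-intersections $-b_1,\dots,-b_k$, where
$$\frac nq=b_1-\cfrac1{b_2-\cfrac1{\ddots-\cfrac1{b_k}}}.$$
**We assume throughout that $b_i\ge3$ for all $i$.** Every such chain occurs. The first case with $k>1$ is $n/q=8/3$.

On an oriented Riemannian 4-manifold, let $A=W^++\frac R{12}$ be the self-dual block of the curvature operator. Denote its eigenvalues by $\alpha_1\le\alpha_2\le\alpha_3$ and set
$$m:=\alpha_1+\alpha_2 .$$
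We call a metric **half-PIC** if $m\ge0$. This implies $R=4\operatorname{tr}A\ge0$.

**Theorem 1.2.** *There are a complete metric $g$ and a function $F$ on $X$ with $\operatorname{Ric}=\nabla^2F$ and $R+|\nabla F|^2=1$ such that the following is true.*

*(a) $g$ has bounded curvature and $R>0$, and it is κ-noncollapsed at all scales.*

*(b) For any divergent sequence $x_i$, the pointed manifolds $(X,R(x_i)g,x_i)$ converge smoothly to $(\mathbb R\times N,\,ds^2+6g_N)$. Moreover, $R(x)\,d(x_0,x)\to\frac32$ as $x\to\infty$.*

*(c) We have $m>0$, and the isometry group of $g$ contains a 2-torus.*

**Corollary 1.3.** *For every $k\ge1$ there are infinitely many pairwise non-homeomorphic, simply connected 4-manifolds with second Betti number $k$ that carry a complete, κ-noncollapsed steady gradient soliton with positive scalar curvature.*

Theorem 1.2 rests on an existence result for expanding solitons over the cones
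$$\gamma_a:=dr^2+a^2r^2g_N,\qquad 0<a\le1 .$$

**Theorem 1.4.** *For every $a\in(0,1]$ there is a half-PIC gradient expanding soliton on $X$ that is asymptotic to $\gamma_a$ and invariant under a 2-torus.*

### 1.4. Open Questions

Our result does not settle the first part of Question 1.1 completely. We use the torus symmetry and the absence of $(-2)$-curves in an essential way.

**Question 1.5.** *Does Theorem 1.2 hold for non-cyclic $\Gamma\subset U(2)$? If $(-2)$-curves are present, is there a steady soliton on the orbifold obtained by contracting them?*

**Question 1.6.** *Are the solitons in Theorem 1.2 unique? Do they arise as singularity models on closed manifolds?*

### 1.5. Overview of the proof

The central idea of [BC] is to place gradient expanders in a larger space, which is a manifold, and to define a degree near the part of that space where compactness holds. We apply this idea to a smaller part, the torus-invariant half-PIC expanders.

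This restriction serves two purposes. First, it makes Ricci-flat bubbles locally hyperkähler, so that we can rule them out although $H_2(X)\neq0$. Second, it determines the fiber over the flat cone $\gamma_1$: a Bochner argument shows that the fiber consists of a single Kähler soliton. So the degree is odd, and there is an expander over every $\gamma_a$.

As $a\to0$, these expanders develop a long neck. We follow it inward from infinity and show that it stays round until its curvature is comparable to the potential. Rescaling at this point gives a steady soliton. Since steady solitons have only one end, no topology is lost in the limit.

Section 2 contains preliminaries and Section 3 recalls the results of [BC]. Section 4 shows that the half-PIC condition is open, and Section 5 establishes properness. Section 6 treats the flat cone and Section 7 the neck. The main results are proved in Section 8.

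## 2. Preliminaries

### 2.1. Conventions

Let $r$ be the pullback to $X$ of the Euclidean radius. We identify $\{r>0\}$ with $\mathbb R_+\times N$. Let $T$ be the quotient by $\Gamma$ of the diagonal torus in $U(2)$. It acts effectively on $X$ and makes $X$ a toric surface. Constants may depend on $\Gamma$.

### 2.2. Basic identities

We write gradient expanding solitons as $\nabla^2F=\operatorname{Ric}+\frac12g$, so $F=-f$ in the notation of [BC]. After adding a constant to $F$,
$$R+|\nabla F|^2=F,\qquad \Delta F=R+2,\qquad \nabla R=-2\operatorname{Ric}(\nabla F).\tag{2.1}$$
If $R\ge0$, then $R\le F$ and $\sqrt F$ is $\frac12$-Lipschitz.

Define $\phi_t$ by $\partial_t\phi_t=-t^{-1}\nabla F\circ\phi_t$ and $\phi_1=\mathrm{id}$. Then $g_t:=t\phi_t^*g$, $t>0$, is a Ricci flow. Set $\Delta_F:=\Delta+\nabla_{\nabla F}$. Hamilton's evolution equation for $A$ [Ham] becomes
$$\Delta_FA+A+2\big(A^2+2A^\#+BB^t\big)=0.\tag{2.2}$$
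Here $B$ is the off-diagonal block of the curvature operator, and $A^\#$ has eigenvalues $\alpha_2\alpha_3,\alpha_1\alpha_3,\alpha_1\alpha_2$. Its trace is the identity $\Delta_FR+R+2|{\operatorname{Ric}}|^2=0$. On a steady soliton the same equations hold without the linear terms $A$ and $R$.

### 2.3. Two facts about Ricci flow

All flows below are complete and have bounded curvature on compact time intervals.

We use **pseudolocality** in the following form [Per, §10], [Lu]. For $v>0$ there is a $c>0$ such that the following holds. If $|{\operatorname{Rm}}|\le\rho^{-2}$ on $B(x,\rho)$ and $\operatorname{vol}B(x,\rho)\ge v\rho^4$ at time 0, then $|{\operatorname{Rm}}|\le(c\rho)^{-2}$ on $B_t(x,c\rho)$ for $0\le t\le(c\rho)^2$.

**Lemma 2.3.** *Suppose that the initial metrics of a sequence of pointed Ricci flows converge smoothly to a manifold of bounded geometry, whose Ricci flow exists on $[0,\tau]$. Then the flows converge smoothly to that flow on $[0,\tau]$, as long as they are defined.*

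*Proof.* Pseudolocality and Shi's estimates, in the version with bounds on the initial data, give a complete subsequential limit with bounded curvature on a short time interval. By uniqueness [CZ], it agrees with the given flow. The length of the interval depends only on geometric bounds for the given flow on $[0,\tau]$, so finitely many repetitions suffice. ∎

### 2.4. The topology of $X$

The manifold $X$ is simply connected, has $H_2(X;\mathbb Z)=\mathbb Z^k$, and has no homology in higher degrees.

**Lemma 2.4.** *Every non-zero class in $H_2(X;\mathbb Z)$ has self-intersection at most $-3$.*

*Proof.* With $x_0=x_{k+1}=0$, the negative of the intersection form is
$$\sum_{i=1}^k(b_i-2)x_i^2+\sum_{i=0}^k(x_{i+1}-x_i)^2\ge1+2 .\qquad∎$$

**Lemma 2.5.** *Consider a smooth action of $T$ on $X$ that is standard on $\{r>2\}$. Let $\Omega\subset X$ be a compact, connected, invariant smooth domain with finite fundamental group and $\chi(\Omega)>0$. Then $\Omega$ is simply connected.*

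*Proof.* We first show that all isotropy groups are connected; compare [MP]. It suffices to consider the action on $X^0=\{r\le3\}$. Near a fixed point, the action is equivalent to the standard action of $S^1\times S^1$ on $\mathbb C^2$. So fixed points are isolated, and there are $\chi(X^0)=k+1$ of them.

Let $E\subset T$ have prime order $\ell$. By Smith theory [Bre, Ch. III], the total $\mathbb Z_\ell$-Betti number of the fixed set of $E$ is at most $k+1$. Each component $C$ of this set contains exactly $\chi(C)$ fixed points of $T$, and $\chi(C)$ is at most the total Betti number of $C$. Summing over $C$ shows that equality holds for each component. So every $C$ contains a fixed point of $T$.

The local model at that point shows that $C$ is fixed pointwise by a subtorus containing $E$. Hence every element of prime order in an isotropy group lies in its identity component. A closed subgroup of a torus with this property is connected.

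Since $\chi(\Omega)>0$, the action has a fixed point in $\Omega$. It therefore lifts to the compact universal cover $\tilde\Omega$ and commutes with the deck group. The orbit space $\tilde\Omega/T$ is a compact, simply connected surface with boundary [OR], so it is a disk.

Let $\sigma$ be a deck transformation. By Brouwer's theorem, $\sigma x=\theta x$ for some $x\in\tilde\Omega$ and $\theta\in T$. So $\theta$ lies in the isotropy group of the image of $x$ in $\Omega$. This group is connected, so it fixes $x$. Thus $\sigma x=x$ and $\sigma=\mathrm{id}$. ∎

## 3. The space of expanding solitons

### 3.1. The results of Bamler and Chen

A *generalized cone* is a metric $dr^2+r(dr\otimes\beta+\beta\otimes dr)+r^2h$ on $\mathbb R_+\times N$, where the 1-form $\beta$ and the metric $h$ on $N$ have regularity $C^{30}$. These metrics form an open subset $\mathcal C$ of an affine Banach space.

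Consider triples $(g,V,\gamma)$ on $X$ such that $\operatorname{Ric}+\frac12\mathcal L_Vg+\frac12g=0$, $V=-\frac12r\partial_r$ for large $r$, and $g$ is asymptotic to $\gamma\in\mathcal C$. Let $\mathcal M$ be the set of such triples modulo compactly supported diffeomorphisms, with the metric topology of [BC, §3.4]. Let $\Pi:\mathcal M\to\mathcal C$ be the continuous projection to $\gamma$. An element is *gradient* if $V=-\nabla F$.

The results of [BC] are stated under a standing hypothesis that a manifold cover of the underlying orbifold has $H_2=0$ and torsion-free $H_1$. This fails for $X$. For a smooth manifold, however, the hypothesis enters in only one place: the exclusion of Ricci-flat blow-up limits in the curvature bound of [BC, §4.3]. None of the following statements uses that bound. In (d) it appears as an assumption.

**Proposition 3.1** ([BC]). *Let $p\in\mathcal M$ be gradient with $\Pi(p)=\gamma_a$, $a\in(0,1]$.*

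*(a) (§§2.4, 3.3) The element $p$ has a smooth representative with $V=-\frac12r\partial_r$ on $\{r>2\}$. We have $R\ge0$, $F=\frac14r^2+O(1)$, and $|\nabla^j(g-\gamma_a+2\operatorname{Ric}_{\gamma_a})|=O(r^{-4-j})$ for all $j$.*

*(b) (§3.6) If $p_i\to p$, then suitable representatives converge in $C^2_{\rm loc}$ and satisfy $|{\operatorname{Rm}}|\le Cr^{-2}$ outside a fixed compact set, with $C$ independent of $i$.*

*(c) (§4.2) There is a $\kappa>0$, independent of $a$ and $p$, such that $\operatorname{vol}B(x,\rho)\ge\kappa\rho^4$ whenever $R\le\rho^{-2}$ on $B(x,\rho)$.*

*(d) (§§4.3, 4.4) If $a\ge a_0>0$, then at every point we have $F\le C(a_0)$ or $|{\operatorname{Rm}}|\le C(a_0)$. A sequence of such elements with uniformly bounded curvature has a subsequence that converges to a gradient element.*

*(e) (§§5.4, 8.3) The space $K$ of decaying symmetric 2-tensors in the kernel of $L=\Delta_F+2\mathring R$ is finite dimensional. Each $h\in K$ lies in $H^1(e^Fdg)$ and satisfies $|h|\le Ce^{-F}$.*

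*(f) (§§8.4, 8.5) There is a real-analytic map $G$ from a neighborhood of $(\gamma_a,0)$ in $\mathcal C\times K$ to $K$ with the following properties. We have $G(\gamma_a,0)=0$, and the derivative of $G$ in the first variable is surjective. The set $\{G=0\}$ is homeomorphic to a neighborhood of $p$, in such a way that $\Pi$ becomes the projection to $\mathcal C$.*

*(g) (§6.1, Appendix B) Every $p'$ sufficiently close to $p$ with $\Pi(p')=\gamma_{a'}$ for some $a'$ is gradient.*

The uniformity in (c) holds because $\kappa$ depends only on a lower bound for Perelman's entropy $\nu[g]$. By [BC, §4.2] and scale invariance,
$$\nu[g]\ge\nu[a^2g_N]-C=\nu[g_N]-C>-\infty .$$

For (g), note that $\{(a',h):G(\gamma_{a'},h)=0\}$ is a finite dimensional analytic set. It is therefore locally connected by piecewise analytic arcs, and the gradient condition is preserved along such arcs.

### 3.2. Invariant solitons

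The torus $T$ acts on $\mathcal C$ and on $\mathcal M$ by pullback. Denote the fixed sets by $\mathcal C^T$ and $\mathcal M^T$.

Suppose that $p$ as above lies in $\mathcal M^T$. Then each $\theta\in T$ agrees near infinity with a unique isometry of $g$ that preserves $V$. These isometries form a smooth action of $T$ on $X$. It commutes with the flow of $V$, so it is standard on $\{r>2\}$. Let $K^T\subset K$ be the subspace of invariant tensors.

**Lemma 3.2.** *A neighborhood of $p$ in $\mathcal M^T$ is homeomorphic to the zero set of the restriction $G:\mathcal C^T\times K^T\to K^T$ near $(\gamma_a,0)$. The derivative of this restriction in the first variable is surjective at $(\gamma_a,0)$.*

*Proof.* We recall the construction of $G$. Given $(\gamma,h)$, consider the metric
$$g'=g+\chi(r)(\gamma-\gamma_a)+h+h',$$
where $\chi$ is a cutoff function supported in $\{r\geq2\}$. There is a unique small $h'\perp K$ such that the soliton operator of $g'$, in the DeTurck gauge relative to $(g,F)$, lies in $K$. Its value is $G(\gamma,h)$.

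If this value vanishes, then $g'$ determines an element of $\mathcal M$ after pullback by a diffeomorphism of bounded displacement, which is unique near infinity.

Both steps are characterized by uniqueness, and all the data are $T$-invariant. So $G$ and the homeomorphism in Proposition 3.1(f) are equivariant. Surjectivity of the restricted derivative follows by averaging over $T$. ∎

**Definition 3.3.** Let $\mathcal H\subset\mathcal M^T$ be the set of gradient, half-PIC elements whose cone is $\gamma_a$ for some $a\in(0,1]$.

## 4. Preservation of the half-PIC condition

The following gap estimate is a self-similar version of an inequality in [BCW].

**Proposition 4.1.** *Consider a gradient expanding soliton in $\mathcal M$ with cone $\gamma_a$, $a<1$. If $m>-\frac13$ everywhere, then $m\ge0$ everywhere.*

*Proof.* Fix a point. Let $P$ be the projection onto the eigenvectors of $\alpha_1,\alpha_2$, extended by radial parallel transport. Then $\operatorname{tr}(PA)\ge m$, with equality at the given point. So (2.2) and $4\alpha_3=R-4m$ give, in the barrier sense,
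$$\Delta_Fm\le-m-2(\alpha_1^2+\alpha_2^2)-4\alpha_3m\le-(1+R-3m)\,m.\tag{4.2}$$
On the other hand, (2.1) gives $\Delta_Fe^{-F}=-(R+2)e^{-F}$.

The cone $\gamma_a$ is conformally flat with $R=6(1-a^2)/(ar)^2$. So $m=(1-a^2)/(ar)^2+O(r^{-4})$ is positive for large $r$.

Suppose that $\ell:=-m$ is positive somewhere. Then $\ell e^F$ attains a positive maximum, and at that point
$$-(1+R+3\ell)\ell\le\Delta_F\ell\le-(R+2)\ell .$$
So $\ell\ge\frac13$ there, a contradiction. ∎

**Corollary 4.3.** *Let $p\in\mathcal H$. Every $p'\in\mathcal M^T$ sufficiently close to $p$ with $\Pi(p')=\gamma_{a'}$, $a'<1$, lies in $\mathcal H$.*

*Proof.* By Proposition 3.1(g) and (b), the element $p'$ is gradient and satisfies $m>-\frac13$. ∎

## 5. Properness

### 5.1. Statement of the main result

**Proposition 5.1.** *There is a constant $C$ such that every element of $\mathcal H$ satisfies $|{\operatorname{Rm}}|\le C(F+1)$.*

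Combined with Proposition 3.1(d) and (b), this gives:

**Corollary 5.2.** *For every $a_0>0$, the set of elements of $\mathcal H$ with $a\ge a_0$ is compact.*

Rational homology balls, such as the quotient of the Eguchi–Hanson space by a free involution, can embed smoothly in $X$ [Kho]. So the intersection form alone does not exclude all bubbles. This is the reason for Lemma 2.5.

### 5.2. Proof

Suppose that the proposition is false. Choose elements $(g_i,F_i)$ of $\mathcal H$ and maximum points $x_i$ of $|{\operatorname{Rm}}|/(F_i+1)$ at which this ratio tends to infinity. Rescale by $Q_i=|{\operatorname{Rm}}|(x_i)\to\infty$.

Recall that $\sqrt{F_i}$ is $\frac12$-Lipschitz. So on any rescaled ball of fixed radius around $x_i$, we have $|{\operatorname{Rm}}|\le2$ for large $i$, and $R+|\nabla F_i|^2\to0$. By Shi's estimates and Proposition 3.1(c), a subsequence converges smoothly to a complete, oriented, non-flat manifold $(Y,x_\infty)$ with Euclidean volume growth and $R=0$.

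The trace of (2.2) shows that $Y$ is Ricci flat. Since $m\ge0$ and $\operatorname{tr}A=0$, we have $A=0$, so $\Lambda^+$ is flat. By [CN], the space $Y$ is ALE, and it has finite fundamental group. Its universal cover is a non-flat hyperkähler ALE space. By [Kro], this cover is diffeomorphic, preserving orientation, to the minimal resolution of a non-trivial ADE singularity. In particular, it contains a sphere of self-intersection $-2$, and $\chi(Y)>0$.

We claim that $Y$ is simply connected. The set $\{|{\operatorname{Rm}}|\ge\frac12\}\subset Y$ is compact, which has two consequences.

- The group $\operatorname{Isom}(Y)$ is compact. By averaging a radial function, we obtain an invariant exhaustion function $u$ on $Y$ without critical points outside a compact set.
- The $T$-orbit of $x_i$ is connected and has $|{\operatorname{Rm}}|=1$, so its rescaled diameter stays bounded. Hence any sequence $\theta_i\in T$, acting on $(X,Q_ig_i)$, subconverges smoothly to an isometry of $Y$.

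Transplant $u$ to a large ball around $x_i$ and average it over $T$. By the second observation, the resulting functions converge to $u$ in $C^1_{\rm loc}$. So for large $c$ and $i$, their $c$-sublevel sets give invariant domains $\Omega_i\subset X$ diffeomorphic to $\{u\le c\}$. This set is homotopy equivalent to $Y$, so Lemma 2.5 proves the claim.

It follows that $Y$, and hence $X$, contains a sphere of self-intersection $-2$. This contradicts Lemma 2.4. ∎

## 6. The fiber over the flat cone

### 6.1. Main result

Let $(J_0,\omega_0)$ be the standard Kähler structure of $\gamma_1$. The canonical bundle of $X$ has degree $b_i-2>0$ on the $i$th exceptional curve. So the theorem of Conlon and Deruelle [CD, Theorem A] applies. It states that the complex surface $X$ carries a unique expanding gradient Kähler–Ricci soliton whose vector field is the lift of $-\frac12r\partial_r$ and whose metric is asymptotic to $\gamma_1$ as in Proposition 3.1(a).

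By uniqueness, this soliton is $T$-invariant. It has $R\ge0$ by Proposition 3.1(a), so the eigenvalues of $A$ are $0,0,R/4$. It therefore defines an element $p_K\in\mathcal H$.

**Proposition 6.1.** *The only element of $\mathcal H$ with cone $\gamma_1$ is $p_K$. At $p_K$ we have $K^T=0$.*

### 6.2. Uniqueness

The following argument is modeled on Witten's proof of the positive mass theorem; compare also [LM, RS].

Let $(g,F)$ represent an element of $\mathcal H$ with cone $\gamma_1$. Then $|\nabla^j(g-\gamma_1)|=O(r^{-4-j})$. Choose a self-dual 2-form $\varphi_0$ that equals the self-dual part of $\omega_0$ for large $r$. Then $\nabla\varphi_0=O(r^{-5})$ and $\operatorname{Rm}=O(r^{-6})$.

For self-dual forms $\varphi$, the Weitzenböck formula gives
$$2\int|\delta\varphi|^2=\int|\nabla\varphi|^2+2\big\langle(\operatorname{tr}A-A)\varphi,\varphi\big\rangle,\tag{6.2}$$
up to a boundary term whose integrand is bounded by $C|\varphi||\nabla\varphi|$. The last term is non-negative because $m\ge0$.

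So (6.2) holds for $\varphi=\psi$ and for $\varphi=\varphi_0+\psi$ whenever $\psi$ has compact support. By Hardy's inequality, it extends to all $\psi$ in the completion $\mathcal D$ of such forms under $\|\nabla\psi\|_{L^2}$.

In particular, $\psi\mapsto\int|\delta\psi|^2$ is coercive on $\mathcal D$. Let $\varphi=\varphi_0+\psi$ minimize $\int|\delta\varphi|^2$. Then $\beta:=\delta\varphi$ is a smooth $L^2$-form with $d^+\beta=0$ and $\delta\beta=0$. For cutoff functions $\chi$ exhausting $X$, Stokes' theorem gives
$$\|d^-(\chi\beta)\|_{L^2}=\|d^+(\chi\beta)\|_{L^2}\le\|d\chi\wedge\beta\|_{L^2}\to0 .$$
So $\beta=du$ for a harmonic function $u$ of finite energy. Since $X$ has a single ALE end, $u$ is constant. Hence $\delta\varphi=0$, and (6.2) implies that $\nabla\varphi=0$.

We now have $\nabla\psi=O(r^{-5})$ and $|\psi|/r\in L^2$ near infinity, so $\varphi-\omega_0\to0$. Thus $\varphi$ is the Kähler form of a parallel complex structure $J$ that is asymptotic to $J_0$.

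The tensor $\nabla^2F=\operatorname{Ric}+\frac12g$ is $J$-invariant, so the flow of $\nabla F$ preserves $J$. On $\{r>2\}$ this flow consists of dilations, so $J=J_0$ there. By Remmert reduction and Hartogs' theorem, the identity map on $\{r>2\}$ extends to a resolution $(X,J)\to\mathbb C^2/\Gamma$; compare [CDS].

The soliton equation shows that the canonical bundle has positive degree on every compact curve. So there is no $(-1)$-curve, and the resolution is minimal. Hence a compactly supported diffeomorphism of $X$ takes $J$ to the standard complex structure. The uniqueness in [CD] now shows that $(g,F)$ represents $p_K$.

### 6.3. Nondegeneracy

We use weighted versions of Koiso's formulas [Koi]; see [LT] for the linear stability of Kähler expanders. All norms are taken in $L^2(e^Fdg)$. Since $L$ preserves the Hermitian and anti-Hermitian parts of a tensor, we may treat these separately.

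Let $h\in K^T$ be Hermitian and set $\eta=h(J\cdot,\cdot)$. The weighted Hodge Laplacian acts on $\eta$ as $-L-1$, because $\operatorname{Ric}-\nabla^2F=-\frac12g$. Since this operator is non-negative and $L\eta=0$, we obtain $h=0$.

Next, let $h=h_{bc}$ be a $T$-invariant symmetric tensor of type $(2,0)$, written in a unitary frame. Decompose $\nabla=\nabla'+\nabla''$ by type and set
$$(Dh)_{abc}=\nabla_ah_{bc}-\nabla_bh_{ac},\qquad(\operatorname{div}_Fh)_c=(\nabla_{\bar a}+F_{\bar a})h_{ac}.$$
Assume first that $h$ has compact support. We have $[\nabla_{\bar b},\nabla_a]h_{bc}=R_{a\bar b}h_{bc}-(\mathring Rh)_{ac}$. Integration by parts and the soliton equation give
$$\tfrac12\|Dh\|^2+\|{\operatorname{div}_Fh}\|^2=\|\nabla'h\|^2-\tfrac12\|h\|^2-\langle\mathring Rh,h\rangle,$$
$$\|\nabla''h\|^2-\|\nabla'h\|^2=\big\langle[\nabla_{\bar a},\nabla_a]h+F_{\bar a}\nabla_ah-F_a\nabla_{\bar a}h,\;h\big\rangle .$$
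The field $J\nabla F$ generates a subgroup of $T$. So $\mathcal L_{J\nabla F}h=0$, which means that
$$F_{\bar a}\nabla_ah_{bc}-F_a\nabla_{\bar a}h_{bc}=-F_{b\bar d}h_{dc}-F_{c\bar d}h_{bd}.$$
Therefore $\|\nabla''h\|^2-\|\nabla'h\|^2=-\|h\|^2$. Combining these identities, we find
$$\|\nabla h\|^2-2\langle\mathring Rh,h\rangle=\|Dh\|^2+2\|{\operatorname{div}_Fh}\|^2 .\tag{6.3}$$

Now let $h$ be the $(2,0)$-part of an element of $K^T$. Apply (6.3) to invariant cutoffs of $h$ and use Proposition 3.1(e). This gives $Dh=0$ and $\operatorname{div}_Fh=0$. Equivalently, the $T^{1,0}X$-valued $(0,1)$-form $\Phi$ corresponding to $\bar h$ satisfies $\bar\partial\Phi=0$ and $\bar\partial^*_F\Phi=0$.

On the open orbit $(\mathbb C^*)^2$, use logarithmic coordinates $z^j=\log w_j$. The components of $\Phi$ depend only on $\operatorname{Re}z\in\mathbb R^2$. So the Poincaré lemma gives $\Phi=\bar\partial Z$ there, where $Z=\sum Z^jw_j\partial_{w_j}$ has invariant coefficients. These coefficients are determined up to constants. We need two bounds on $Z$.

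*Near the toric divisors.* On a bounded polydisk in an affine toric chart we have $|dZ^j|\le C/|w_j|$. Integrating first in $|w_j|$ and then in the other variable gives $|Z^j|\le C(1+|\log|w_j||)$. So $|Z|$ is locally bounded on $X$.

*Near infinity.* In the standard coordinates of $\mathbb C^2$ we have $|dZ^j|\le Ce^{-r^2/4}/|w_j|$. So $Z^j$ has a limit along each ray in the open orbit, and this limit does not depend on the ray. After subtracting it and integrating along rays, we get $|Z|\le Ce^{-r^2/8}$.

The toric divisors have real codimension 2, so they can be cut off by functions whose gradients tend to zero in $L^1_{\rm loc}$. Since $|\Phi|e^F$ is bounded, we may integrate by parts:
$$\|\Phi\|^2=\langle\bar\partial Z,\Phi\rangle=\langle Z,\bar\partial_F^*\Phi\rangle=0 .$$
This proves Proposition 6.1. ∎

## 7. The neck

### 7.1. Main result

A point $x$ is the **center of an ε-neck** if $(X,R(x)g,x)$ is ε-close in $C^{[1/\varepsilon]}$ to the region $(-\varepsilon^{-1},\varepsilon^{-1})\times N$ of the cylinder $(\mathbb R\times N,\,ds^2+6g_N)$, with $x\in\{0\}\times N$. We fix a small $\varepsilon_0>0$.

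Consider an element of $\mathcal H$. We say that $x$ **escapes** if $\phi_t(x)\to\infty$ as $t\to0$. In this case we call $\{\phi_t(x):0<t\le1\}$ the **outer trajectory** of $x$. As $t\to0$, the metrics $g_t$ converge near $x$ to the cone $\gamma_a$, by Proposition 3.1(a).

**Proposition 7.1.** *For every $\varepsilon\in(0,\varepsilon_0]$ there is an $\eta=\eta(\varepsilon)\in(0,\frac1{100})$ with the following property. Consider an element of $\mathcal H$ with $a\le\eta$ and an escaping point $x$. If $R\le\eta F$ along the outer trajectory of $x$, then $x$ is the center of an ε-neck.*

### 7.2. Two lemmas

**Lemma 7.2.** *Suppose that the outer trajectory of $x$ consists of centers of $2\varepsilon_0$-necks, and set $\rho(t):=R_{g_t}(x)$. Then $\frac12\rho^2\le\rho'\le\rho^2$ on $(0,1]$. The quantities $R/F$ and $RF$ at $\phi_t(x)$ are increasing in $t$, and*
$$RF\ge\frac{3(1-a^2)}{2a^2}.$$

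*Proof.* On a neck, $\Delta R+2|{\operatorname{Ric}}|^2=(\frac23+O(\varepsilon_0))R^2$. This gives the first claim.

Set $u(t)=F(\phi_t(x))$. By (2.1) we have $u'\le0$ and $(tu)'=R(\phi_t(x))\ge0$. So $R/F=t\rho/u$ and $RF=\rho\cdot tu$ are increasing. As $t\to0$, the second quantity converges to the value of $\frac14r^2R_{\gamma_a}$. ∎

**Lemma 7.3.** *Let $y$ be the center of a $2\varepsilon_0$-neck with $R\le F/100$ and $RF\ge10^6$ at $y$. Then the component of the level set of $F$ through $y$ is a cross-section of the neck, on which $\nabla F\ne0$.*

*Proof.* On the ball of radius $50R(y)^{-1/2}$, the quantities $F$ and $|\nabla F|^2=F-R$ are within a factor of 2 of $F(y)$. The identity $\nabla R=-2\operatorname{Ric}(\nabla F)$ and the bound $|\nabla R|\le C\varepsilon_0R^{3/2}$ give
$$|{\operatorname{Ric}}(\nabla F)|\le C\varepsilon_0R\,|\nabla F| .$$
So $\nabla F$ makes an angle $O(\varepsilon_0)$ with the axis of the neck, and the level set is a graph over $N$. ∎

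### 7.3. Proof of Proposition 7.1

If $a$ is small, then $\phi_t(x)$ is the center of an ε-neck for all sufficiently small $t$, because the cone is thin. By a continuity argument in $t$, it therefore suffices to prove the following.

**Claim 7.4.** *The following holds for small $\eta$. If $a\le\eta$, if $R(x)\le\eta F(x)$, and if the outer trajectory of $x$ consists of centers of $2\varepsilon$-necks, then $x$ is the center of an $\varepsilon/2$-neck.*

Consider a sequence of counterexamples $x_i$ with $\eta_i\to0$. Set $Q_i=R(x_i)$ and pass to a subsequence such that one of the following cases occurs.

**Case 1: $Q_i$ is bounded.** Let $\tau_i=\lim_{t\to0}\rho_i(t)$. Rescale the flows parabolically by $\tau_i$, so that time 1 becomes time $\tau_i$. Since $a_i\to0$, the rescaled metrics at suitable times $t_i\to0$ converge to the cylinder of scalar curvature 1. The flow of this cylinder becomes extinct at time $\frac32$.

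By Lemma 7.2 we have $Q_i/\tau_i\le1+Q_i$. So the rescaled scalar curvature at $x_i$ is uniformly bounded up to time $\tau_i$. By Lemma 2.3, this forces $\limsup\tau_i<\frac32$. The same lemma then shows that the final time-slices subconverge to a round cylinder, a contradiction.

**Case 2: $Q_i\to\infty$.** We first establish a splitting statement.

(∗) *Suppose that the outer trajectory of $y_i$ consists of centers of $2\varepsilon$-necks, and that $R(y_i)\to\infty$ and $R(y_i)/F(y_i)\to0$. Then the manifolds $(X,R(y_i)g_i,y_i)$ subconverge smoothly to a product $\mathbb R\times(N,h)$, where the sectional curvatures of $h$ are $\frac16+O(\varepsilon)$.*

To see this, write $S=R(y_i)$. There are uniform constants $c,C>0$ such that
$$|{\operatorname{Rm}}_{g_t}|\le CS\qquad\text{on}\quad B_{g}(y_i,50S^{-1/2})\times[1-c/S,\,1+c/S].$$
For $t\le1$ this follows from the neck assumption, and for $t\ge1$ from pseudolocality. Shi's estimates give the corresponding derivative bounds on a slightly smaller set.

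Let $Z_i$ be the cross-section through $y_i$ from Lemma 7.3. Since $g_t=t\phi_t^*g$, the same bounds hold for the metric $g$ on the tube
$$\bigcup_{|t-1|\le c/2S}\phi_t(Z_i).$$
Consider the function $v=S^{1/2}(F-F(y_i))/|\nabla F|(y_i)$. With respect to the metric $Sg$, we have $|\nabla v|(y_i)=1$. On the tube,
$$|\nabla^2v|\le CS^{1/2}/|\nabla F|(y_i)\to0 .$$
Starting from $Z_i$, the flow $\phi_t$ reaches the levels $v=\pm L$ in a time comparable to
$$\frac{L}{S^{1/2}|\nabla F|(y_i)}=o(1/S).$$
So for any fixed $L$ and large $i$, the tube contains the rescaled ball of radius $L/2$ around $y_i$. We therefore obtain a complete limit on which $\nabla v$ is a parallel unit vector field. The zero level of $v$ is the limit of the $Z_i$. This proves (∗).

Now rescale the flows parabolically by $Q_i$ around $(x_i,1)$. By Lemma 7.2, statement (∗) applies to $y_i=\phi_{t_i}(x_i)$ whenever $t_i\le1$ and $Q_i(1-t_i)$ is bounded. This gives uniform curvature bounds at bounded distances and times.

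So the flows subconverge to an ancient flow $\mathbb R\times(N,h(t))$, in which $h(t)$ has uniformly pinched positive sectional curvature. By Hamilton's pinching estimate, such a flow is round [BHS]. Since diffeomorphic spherical space forms are isometric, the limit is the standard shrinking cylinder. This contradicts the choice of $x_i$. ∎

## 8. The main argument

### 8.1. The degree

*Proof of Theorem 1.4.* Fix $a_0\in(0,1)$. Let $I=\{\gamma_a:a_0\le a\le1\}$, which is a line segment in $\mathcal C^T$. The set $\mathcal H_I=\mathcal H\cap\Pi^{-1}(I)$ is compact by Corollary 5.2.

By Lemma 3.2 and Proposition 6.1, the map $\Pi:\mathcal M^T\to\mathcal C^T$ is a local homeomorphism at $p_K$. So every element of $\mathcal M^T\cap\Pi^{-1}(I)$ near $p_K$, other than $p_K$ itself, has $a<1$. All other elements of $\mathcal H_I$ have $a<1$ as well. By Corollary 4.3, it follows that $\mathcal H_I$ is open in $\mathcal M^T\cap\Pi^{-1}(I)$.

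Each $p\in\mathcal H_I$ has a chart as in Lemma 3.2. After shrinking the chart, we can find a finite dimensional space $W_p$ of invariant variations of the cone that the derivative of $G$ maps onto $K^T$, at every point of the chart. Cover $\mathcal H_I$ by finitely many such charts, with union $U$. By the previous paragraph, we may shrink the charts so that $U\cap\Pi^{-1}(I)=\mathcal H_I$.

Let $W$ be the span of the corresponding spaces $W_p$ and of the direction of $I$. Set
$$Q=(\gamma_1+W)\cap\mathcal C^T,\qquad P=U\cap\Pi^{-1}(Q).$$
In each chart, $P$ is the zero set of a submersion from an open subset of $Q\times K^T$ to $K^T$. So $P$ is a Hausdorff topological manifold of dimension $\dim Q$.

The map $\Pi:P\to Q$ need not be proper. However, the connected compact set $I$ has the compact preimage $\mathcal H_I$. So the mod 2 degree of $\Pi$ over $I$ is defined, and it equals the degree over any point of $I$ [Dol, VIII.4]. This is the localization used in [BC, §10.2].

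The point $\gamma_1$ has a single preimage, at which $\Pi$ is a local homeomorphism. So the degree is 1, and every point of $I$ has a preimage in $\mathcal H$. ∎

### 8.2. The steady limit

*Proof of Theorem 1.2.* Choose elements $(g_i,F_i)$ of $\mathcal H$ with $a_i\to0$, and set $\eta_0=\eta(\varepsilon_0)$.

**Choice of base points.** Follow a trajectory of $\phi_t$ inward from infinity, where $R/F$ tends to zero. As long as $R\le\eta_0F$, it consists of centers of $\varepsilon_0$-necks, by Proposition 7.1. This cannot continue for all $t>0$, because $\rho'\ge\frac12\rho^2$ would force $\rho$ to blow up in finite time.

So there is a first point $x_i$ at which $R=\eta_0F_i$. By Lemma 7.2, we have $\lambda_i:=F_i(x_i)\to\infty$.

By Lemma 7.3, the components of the level sets of $F_i$ along the outer trajectory of $x_i$ form a tube $E_i\cong N\times[0,\infty)$. This tube is the end of $X$. Its complement has compact closure $X_i$, and the interior of $X_i$ is diffeomorphic to $X$.

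**Convergence.** Set $\hat g_i=\lambda_ig_i$ and $\hat F_i=F_i-\lambda_i$. With respect to $\hat g_i$,
$$\nabla^2\hat F_i=\operatorname{Ric}+\frac{\hat g_i}{2\lambda_i},\qquad R+|\nabla\hat F_i|^2=1+\frac{\hat F_i}{\lambda_i}.$$
By Propositions 5.1 and 3.1(c), a subsequence of $(X,\hat g_i,\hat F_i,x_i)$ converges smoothly to a complete steady soliton $(M,g,F,x_\infty)$ with $R+|\nabla F|^2=1$.

The limit has bounded curvature, is κ-noncollapsed at all scales, and is half-PIC. Since $R(x_\infty)=\eta_0$, the strong maximum principle gives $R>0$.

**The topology of the limit.** Let $\sigma(s)$, $s\ge0$, be the trajectory of $\nabla F$ starting at $x_\infty$. It is the limit of the outer trajectories of the points $x_i$. So it consists of centers of $2\varepsilon_0$-necks and satisfies $R\le\eta_0$. In particular, $\frac d{ds}F(\sigma(s))\ge1-\eta_0$.

As in Lemma 7.3, the components of the level sets of $F$ along $\sigma$ are cross-sections. They form a properly embedded tube $E\cong N\times[0,\infty)$.

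Munteanu and Wang [MW] proved that a complete steady gradient soliton has only one end, unless it is the product of a line with a compact Ricci-flat manifold. Since $R>0$, it follows that $M^0=\overline{M\setminus E}$ is compact.

The cross-sections $\partial E_i$ converge smoothly to $\partial E$. So the convergence maps, after a small isotopy, take $M^0$ onto the compact domain in $X$ that is bounded by $\partial E_i$. This domain is $X_i$. Hence $M$ is diffeomorphic to $X$, preserving orientation. This proves (a).

**Asymptotics.** Along $\sigma$ we have
$$\frac d{ds}R=-\Delta R-2|{\operatorname{Ric}}|^2\le-\tfrac12R^2,$$
so $R\to0$. Fix $\varepsilon\le\varepsilon_0$ and suppose that $R(\sigma(s))<\eta(\varepsilon)$. For large $i$, the points that approximate $\sigma(s)$ satisfy $R\le\eta(\varepsilon)F_i$. By Lemma 7.2, the same bound holds along their outer trajectories. So Proposition 7.1 shows that $\sigma(s)$ is the center of a $2\varepsilon$-neck.

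Every point of $E$ lies on the cross-section through some $\sigma(s)$, so the convergence to the cylinder follows. It implies that $\frac d{ds}R=-(\frac23+o(1))R^2$, and hence $sR(\sigma(s))\to\frac32$.

Since $|\nabla F|\le1$ everywhere and $|\nabla F|\to1$ along $\sigma$, we also have $d(x_\infty,\sigma(s))/s\to1$. This proves (b).

**Curvature and symmetry.** The computation leading to (4.2) gives $\Delta_Fm\le0$ on $M$ in the barrier sense. Since $m>0$ on the necks, the strong maximum principle gives $m>0$ everywhere.

Finally, choose bases of the Killing fields generating $T$ whose 1-jets at $x_i$ are orthonormal with respect to $\hat g_i$. They subconverge to two linearly independent, commuting Killing fields on $M$ that annihilate $F$. The function $F$ is proper, so the isometries preserving it form a compact group. The closure of the subgroup generated by the two fields therefore contains a 2-torus. This proves (c). ∎

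*Proof of Corollary 1.3.* Apply Theorem 1.2 to chains of length $k$ with entries $b_i\ge3$. The determinant of the intersection form has absolute value $n$, and $n$ takes infinitely many values. ∎
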